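\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Birational morphisms between threefolds]{Decompositions of birational morphisms between threefolds without the toric hypothesis}
\author{Claude}
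\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar asked whether a birational morphism between smooth projective threefolds is a composite of smooth blow-downs and flops, and Xie proved that toric morphisms are. We show that every such morphism is a composite of smooth blow-downs and limits of Atiyah flops. The limits are genuine Atiyah flops wherever the morphism is toric in local analytic coordinates. They cannot be avoided in general, even if the morphism is equivariant for a two-dimensional torus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\Cc$. By Castelnuovo's theorem, a proper birational morphism of smooth surfaces contracts $(-1)$-curves one at a time. Koll\'ar proposed the following analogue \cite[Question 4]{Kol08}:

\vspace{.5em}
{\it Is every birational morphism $f:X\to Y$ between smooth projective threefolds a composite of smooth blow-downs and flops?}
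\vspace{.5em}

\noindent Xie \cite[Theorem 1.1]{Xie26} proved this for projective toric morphisms, and reports that C.~Jiang proved it when $\rho(X/Y)=2$. For arbitrary morphisms the closest result is due to H.-K.~Chen \cite{Ch24}, building on \cite{CH11,Ch16}. It says that smooth blow-downs suffice if one may also contract to a singular terminal threefold, flop there, and resolve again. Such a step need not be a flop of smooth threefolds. We show that it is nevertheless a composite of degenerations of the one flop that occurs in the toric case.

A \emph{$(-1,-1)$-curve} is a smooth rational curve with normal bundle $\Oo(-1)^{\oplus2}$ in the smooth locus of a threefold. An \emph{Atiyah flop} is the simultaneous flop of a finite, possibly empty, set of disjoint $(-1,-1)$-curves.

\begin{defn}\label{def: limit}
A birational map $X\dasharrow X'$ of smooth threefolds is a \emph{limit of Atiyah flops} if it is induced by projective birational morphisms $X\to W\leftarrow X'$ with the following properties.
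\begin{itemize}
\item $W$ is terminal, and both morphisms are isomorphisms over its smooth locus.
\item Over a small analytic neighbourhood $U$ of each singular point of $W$, the diagram is the central fibre of a diagram of proper morphisms $\cX\to\cU\leftarrow\cX'$ of flat families over a disc $\Delta$. Here $\cX$ and $\cX'$ are smooth over $\Delta$, and $X_t\dasharrow X'_t$ is an Atiyah flop for every $t\ne0$.
\end{itemize}
\end{defn}

For example, let $U_t=\{uv=(y^2-x^3)(x-t)\}$. The blow-ups of the ideals $(u,x-t)$ and $(v,x-t)$ have one singular point each, with equation $uv=y^2-x^3$. Blowing up these points gives smooth threefolds $X_t$ and $X'_t$. For $t\neq0$ they differ by the Atiyah flop of two curves. For $t=0$ the two curves merge and run into the singular point. The resulting curve on $X_0$ has $K$-degree $1$, and $X_0\dasharrow X_0'$ is not a flop.

Fix analytic coordinates centred at a point $y$ of a smooth threefold $Y$. We call a birational morphism $V\to Y$ \emph{toric at $y$} if, over a neighbourhood of $y$, it is the restriction of a proper toric birational morphism $X_\Sigma\to\Aa^3$.

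\begin{thm}\label{thm: main}
Let $f:X\to Y$ be a projective birational morphism between smooth quasi-projective threefolds. Then $f$ factors as
\[
X=X_0\dasharrow X_1\dasharrow\cdots\dasharrow X_n=Y,
\]
where every $X_i$ is smooth and projective over $Y$, and every $X_i\dasharrow X_{i+1}$ is one of the following:
\begin{enumerate}
\item a limit of Atiyah flops, or
\item a smooth point blow-down, or
\item a smooth curve blow-down.
\end{enumerate}
If $f$ is toric at $y\in Y$, then so is every $X_i\to Y$, in the same coordinates, and the steps of type $(1)$ are Atiyah flops over a neighbourhood of $y$.
\end{thm}

The last assertion contains Xie's theorem, and answers the question as posed for a larger class, in which no torus has to act.

\begin{cor}\label{cor: toroidal}
Suppose that $f$ is toric at every point of $Y$ in some analytic coordinates, for instance that $f$ is toroidal. Then $f$ is a composite of smooth blow-downs and Atiyah flops, through varieties projective over $Y$.
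\end{cor}

For arbitrary $f$, the answer is positive on the underlying differentiable manifolds.

\begin{cor}\label{cor: smooth}
Each step of type $(1)$ becomes an Atiyah flop after arbitrarily small, compactly supported $C^\infty$ perturbations of the almost complex structures of $X_i$ and $X_{i+1}$. The perturbed structures are integrable near the flopping and the flopped curves.
\end{cor}

Limits are needed as soon as the dimension of the torus drops from three to two.

\begin{thm}\label{thm: counter}
Let $T=(\Cc^*)^2$ act on $\Aa^3$ by $(\lambda,\mu)\cdot(x,y,z)=(\lambda^2x,\lambda^7y,\mu z)$. There is a $T$-equivariant projective birational morphism $X\to\Aa^3$, with $X$ smooth and $\rho(X/\Aa^3)=8$, such that $X$ admits neither a flop nor a smooth blow-down, even in the analytic category.
\end{thm}

The deformations in Theorem \ref{thm: main} are local and depend on the step; we do not claim that $f$ itself deforms to a composite of blow-downs and flops. We also leave open whether limits can be avoided when the exceptional divisor of $f$ has simple normal crossings.

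\vspace{.5em}
\noindent\textit{Strategy}: We start from H.-K.~Chen's theorem, which leaves us with a flop $Z\dasharrow Z^+$ of terminal threefolds and a resolution of each side. There are two difficulties:
\begin{enumerate}
\item the flopping curves may pass through singular points of $Z$, of any type;
\item the two resolutions need not correspond to each other.
\end{enumerate}
For (1) we deform a neighbourhood of the flopping curves \emph{without changing the singularities} of $Z$ or $Z^+$, so that the resolutions deform too. In a general such deformation the curves leave the singular points and split into $(-1,-1)$-curves (Proposition \ref{prop: move}). For smooth $Z$ this splitting is classical, see \cite{Fri86,BKL01}. Our argument is the usual generic transversality argument, run on a resolution, and needs no case analysis. For (2) we use the nearby fibres to transport the resolution of $Z$ to $Z^+$, and we remove the remaining mismatch by induction on the length of the resolution.

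\section{Preliminary}

We use the terminology of \cite{KM98}. The sheaf of vector fields on a complex space $Z$ is denoted by $T_Z$.

\subsection{Flops in families}
A \emph{flopping contraction} is a small projective birational morphism $g:Z\to W$ from a terminal threefold onto a normal one, such that $K_Z$ is numerically trivial over $W$. Then $W$ is terminal, $K_Z=g^*K_W$ and $R^1g_*\Oo_Z=0$. If $-H$ is a $g$-ample Cartier divisor, the \emph{flop} is $Z^+=\operatorname{Proj}_W\bigoplus_{m\ge0}g_*\Oo_Z(mH)$. The morphism $Z^+\to W$ is again a flopping contraction, with flop $Z$.

\begin{thm}[{\cite[(11.4), (11.10)]{KM92}}]\label{thm: KM}
Suppose that $C=g^{-1}(w)$ is a curve, and let $\cZ\to(B,0)$ be a flat deformation of the analytic germ of $Z$ along $C$. Then $g$ extends to a contraction $G:\cZ\to\cW$ onto a flat deformation of $(W,w)$. The flop $\cZ^+\to\cW$ exists and commutes with base change.
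\end{thm}

\subsection{Feasible resolutions}
A \emph{$w$-morphism} is a projective birational morphism $V\to Z$ of terminal threefolds, with $-K_V$ relatively ample, which contracts a single prime divisor $E$ to a point $P$ with discrepancy $1/r$, where $r$ is the index of $P$. Every terminal threefold is resolved by a tower of $w$-morphisms \cite{Ch16}. Following \cite{Ch24}, we call the resolution \emph{feasible} if the tower has the least possible length, and we denote this length by $d(Z)$.

A $w$-morphism is the blow-up of an $\fm_P$-primary ideal, and such ideals are the same in the algebraic and the analytic local ring. So these notions depend only on the analytic germs of $Z$ at its singular points. If $Z$ is $\Qq$-factorial and $X\to Z$ is feasible, then $d(Z)=\rho(X/Z)$.

Feasible resolutions are not unique, but they are rigid.

\begin{lem}\label{lem: rigid}
Let $\pi:X\to Z$ be a feasible resolution and $P\in Z$ a singular point. Near $P$, the morphism $\pi$ is the blow-up of an $\fm_P$-primary ideal $I_P$ with the following property. For every holomorphic family of isomorphisms of germs $\phi_t:(Z,P)\to(Z',P')$ with connected parameter space, the ideal $\phi_t(I_P)$ is independent of $t$. In particular, local vector fields on $Z$ lift to $X$.
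\end{lem}

\begin{proof}
Only finitely many divisors centred at a terminal point have discrepancy at most $1$. Indeed, take a resolution on which the preimage of the point is a divisor. Its components have positive discrepancy, so every other divisor centred at the point has discrepancy greater than $1$. A $w$-morphism is determined by its exceptional divisor $E$, because $-E$ is relatively ample. Hence there are only finitely many towers of $w$-morphisms of a given length over a given germ.

Let $E_1,\dots,E_k$ be the exceptional divisors over $P$, in the order of the tower. Choose $n_i>0$ such that $-\sum n_iE_i$ is very ample over $(Z,P)$, and put $I_P=\pi_*\Oo_X(-\sum n_iE_i)$. Then $\pi$ is the blow-up of $I_P$. The ideal $\phi_t(I_P)$ is defined by the same formula from a tower of length $k$ over $(Z',P')$, so it takes finitely many values. If $\fm_P^N\subset I_P$, it also defines a continuous map from the parameter space to a Grassmannian of $\Oo_{Z',P'}/\fm_{P'}^N$. Thus it is constant.

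The flow of a vector field fixes the isolated singular point $P$. It therefore preserves $I_P$ and lifts to $X$.
\end{proof}

Let $Z\to W\leftarrow Z^+$ be a nontrivial flop of projective $\Qq$-factorial terminal threefolds, and let $X\to Z$ and $X'\to Z^+$ be arbitrary feasible resolutions. We call $X\dasharrow X'$ a \emph{desingularized flop}. It is \emph{over} a variety $V$ if $W$ maps to $V$.

\begin{thm}[{H.-K.~Chen, \cite[Theorems 1.1 and 1.2]{Ch24}}]\label{thm: Chen}
Let $V$ be a projective $\Qq$-factorial terminal threefold and $\tilde V\to V$ a feasible resolution.
\begin{enumerate}
\item Any other feasible resolution of $V$ is connected to $\tilde V$ by desingularized flops over $V$.
\item If $X\to V$ is a birational morphism from a smooth projective threefold, then $X\dasharrow\tilde V$ is a composite of smooth blow-downs and desingularized flops of projective threefolds over $V$.
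\end{enumerate}
\end{thm}

In \cite{Ch24} these results are phrased for resolutions of minimal Picard number, which are shown there to be the feasible ones. The words ``over $V$'' do not appear in the two statements there, but they are part of the construction: one runs the MMP over $V$ and factors each step over the base of its extremal contraction.

\subsection{Locally trivial deformations}\label{subsec: T1}
A deformation $\cZ\to B$ is \emph{locally trivial} if it is a product over $B$ near each point of $\cZ$. It then has Kodaira--Spencer maps $\kappa_b:T_bB\to H^1(Z_b,T_{Z_b})$.

Let $\cZ\to\Delta$ be any flat family with isolated singularities, over a disc with coordinate $t$. If locally $\cZ\subset\Cc^n\times\Delta$ has ideal $J$, then $\cT^1_{\cZ/\Delta}$ is the cokernel of $T_{\Cc^n}|_{\cZ}\to\mathcal{H}om(J,\Oo_\cZ)$. It is a coherent sheaf, supported where the family is not smooth. We use two standard facts, see \cite[Appendix C]{GLS07}.
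\begin{itemize}
\item[(T1)] The long exact sequence of multiplication by $t$ gives an injection $\cT^1_{\cZ/\Delta}/t\cT^1_{\cZ/\Delta}\hookrightarrow\cT^1_{Z_0}$.
\item[(T2)] The homomorphism $h\mapsto\partial h/\partial t$ defines a section $\theta$ of $\cT^1_{\cZ/\Delta}$. Its germ at a point vanishes if and only if $\partial/\partial t$ lifts to $\cZ$ near that point, that is, if and only if the family is a product there.
\end{itemize}

\section{Moving a flop off the singular points}

In this section $g:Z\to W$ is a flopping contraction with flop $Z^+$, and $C=g^{-1}(w)$ is a curve. We replace $W$ by a small Stein neighbourhood of $w$ in which $w$ is the only singular point, and we shrink it and its deformations when necessary.

\begin{prop}\label{prop: move}
The diagram $Z\to W\leftarrow Z^+$ has a flat deformation $\cZ\to\cW\leftarrow\cZ^+$ over a disc such that
\begin{enumerate}
\item both $\cZ$ and $\cZ^+$ are locally trivial, and
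\item for $t\ne0$, the exceptional locus of $Z_t\to W_t$ is a disjoint union of $(-1,-1)$-curves in the smooth locus of $Z_t$, and $Z_t^+$ is their Atiyah flop.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem: family}
There is a locally trivial deformation $\cZ\to B$ of $Z$ over a ball of positive dimension such that, for every $b\in B$,
\begin{itemize}
\item[(a)] $H^1(Z_b,\Oo_{Z_b})=0$, and $H^2(Z_b,\cF)=0$ for every coherent sheaf $\cF$;
\item[(b)] $K_{Z_b}$ has degree zero on every compact curve;
\item[(c)] $\kappa_b:T_bB\to H^1(Z_b,T_{Z_b})$ is surjective.
\end{itemize}
\end{lem}

\begin{proof}
The space $H^1(Z,T_Z)=(R^1g_*T_Z)_w$ is finite dimensional. It is the first cohomology of the topological restriction of $T_Z$ to $C$. In each component of $C$ choose a small closed disc consisting of smooth points of both $C_{\rm red}$ and $Z$. Let $C_1$ be the union of these discs and $C_0$ the closure of $C\setminus C_1$. Neither set contains a component of $C$, so each has a basis of Stein neighbourhoods in $Z$ by \cite{Siu76}. By the Mayer--Vietoris sequence, $H^1(Z,T_Z)$ is spanned by the classes of vector fields $\xi_1,\dots,\xi_N$, with $N\ge1$, defined near the circles $C_0\cap C_1$.

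Glue small neighbourhoods of $C_0\times\{0\}$ and $C_1\times\{0\}$ in $Z\times\Cc^N$ by the map
\[
(z,b)\longmapsto\Bigl(\exp\bigl(\textstyle\sum_jb_j\xi_j\bigr)(z),\,b\Bigr).
\]
There are only two pieces, so no cocycle condition arises. We obtain a locally trivial deformation $\cZ\to B$ of the germ $(Z,C)$ for which $\kappa_0$ is surjective.

Let $G:\cZ\to\cW$ be the contraction of Theorem \ref{thm: KM}, and let $\Lambda\subset\cW$ be the set of points with positive dimensional fibre. Since $\Lambda\cap W=\{w\}$, we may assume that $\cW$ is Stein, that $\Lambda$ is finite over $B$, and that the fibres of $G$ have dimension at most one. Then $R^2G_*$ vanishes on coherent sheaves, which gives the second half of (a), and $R^1G_*$ is right exact. So for coherent $\cF$ on $\cZ$, the direct image $M(\cF)$ of $R^1G_*\cF$ on $B$ is coherent, and its fibre at $b$ is $H^1(Z_b,\cF|_{Z_b})$.

Let $\cL$ be a line bundle on $\cZ$ that is trivial on $Z$. By Nakayama's lemma $M(\cL)=0$ near $0$. For $\cL=\Oo_\cZ$ this completes (a). By right exactness also $M(\fm_0\cL)=0$, where $\fm_0$ is the ideal of $0\in B$. Hence a trivializing section of $\cL|_Z$ extends, and $\cL$ is trivial near $C$. Applying this to a Cartier multiple of $K_{\cZ/B}$ gives (b).

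Finally, $T_{\cZ/B}|_{Z_b}=T_{Z_b}$ by local triviality. The maps $\kappa_b$ are the fibres of a homomorphism $T_B\to M(T_{\cZ/B})$. It is surjective at $0$, hence near $0$.
\end{proof}

\begin{lem}\label{lem: generic}
For $b$ outside a nowhere dense analytic subset of $B$, the irreducible compact curves of $Z_b$ lie in the smooth locus and are disjoint $(-1,-1)$-curves.
\end{lem}

\begin{proof}
By (a), every reduced compact curve in $Z_b$ has $H^1(\Oo)=0$. So the irreducible ones are smooth and rational, and two of them meet in at most one point, transversally.

Fix a feasible resolution $X\to Z$. The gluing in Lemma \ref{lem: family} takes place in the smooth locus. It therefore also gives a family $\cX\to\cZ$, smooth over $B$, whose fibres $\pi_b:X_b\to Z_b$ are feasible resolutions. Let $\cE$ be the normalization of the strict transform of $G^{-1}(\Lambda)_{\rm red}$ in $\cX$. It is proper over $B$. Apply generic smoothness to $\cE$ and to $(\cE\times_\cX\cE)_{\rm red}$. For $b$ outside a nowhere dense analytic subset we obtain:
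\begin{itemize}
\item[(i)] the strict transform $\Gamma\subset X_b$ of each irreducible compact curve of $Z_b$ extends to a smooth family of curves in $\cX$ over a neighbourhood of $b$;
\item[(ii)] if two such curves meet, then their extensions meet along a section.
\end{itemize}

Fix such a point $b$ and such a curve $\Gamma$, with normal bundle $N$. By Lemma \ref{lem: rigid} vector fields lift to $X_b$, so there is a homomorphism $T_{Z_b}\to\pi_{b*}N$. Its cokernel has finite support. By (a) and (c), both maps in
\[
T_bB\xrightarrow{\ \kappa_b\ }H^1(Z_b,T_{Z_b})\longrightarrow H^1(\Gamma,N)
\]
are surjective. The composite is the obstruction to extending $\Gamma$ to first order, and it vanishes by (i). Thus $H^1(\Gamma,N)=0$, so $N=\Oo(n_1)\oplus\Oo(n_2)$ with $n_1,n_2\ge-1$.

Write $K_{X_b}=\pi_b^*K_{Z_b}+\sum a_iE_i$. All $a_i$ are positive, and $\bigcup E_i$ is the preimage of the singular locus. By (b) and adjunction,
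\[
0\le\sum a_iE_i\cdot\Gamma=K_{X_b}\cdot\Gamma=-2-n_1-n_2\le0.
\]
Hence $\Gamma$ meets no $E_i$, and $n_1=n_2=-1$.

Suppose that two of these curves $\Gamma_1,\Gamma_2$ meet at a point $p$. Let $N_1,N_2$ be their normal bundles, and let $N'$ be the image of $T_{Z_b}\to N_1\oplus N_2$. By (i), (ii) and transversality, there are local trivializations of $\cZ$ in which both curves are constant. So every Kodaira--Spencer class is represented by vector fields tangent to both curves, and the argument above gives $H^1(N')=0$. On the other hand $N'$ has finite colength in $N_1\oplus N_2$. This colength is positive, because the fibre of $N_1\oplus N_2$ at $p$ has dimension four. Thus $\chi(N')<\chi(N_1\oplus N_2)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: move}]
Restrict $\cZ\to B$ to a small disc $\Delta$ in a general line through $0$, and let $\cZ^+$ be the flop given by Theorem \ref{thm: KM}. Then (2) follows from Lemma \ref{lem: generic}. It remains to prove that $\cZ^+$ is locally trivial.

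Put $\tau(Z)=\sum_P\dim\cT^1_{Z,P}$. After shrinking, the locus where $\cZ^+\to\Delta$ is not smooth is finite over $\Delta$. Hence the direct image $M$ of $\cT^1_{\cZ^+/\Delta}$ on $\Delta$ is coherent. By (2), over the punctured disc $\Delta^*$ the flop identifies neighbourhoods of the non-smooth loci of $\cZ$ and $\cZ^+$. So $\cZ^+$ is locally trivial over $\Delta^*$, and $M$ has rank $\tau(Z)$. By (T1),
\begin{equation}\label{eq: tau}
\tau(Z)=\operatorname{rank}M\le\dim M/tM\le\tau(Z^+).
\end{equation}
The same construction starting from $Z^+$ gives $\tau(Z^+)\le\tau(Z)$. So equality holds throughout \eqref{eq: tau}, and $M$ is free at $0$. The section $\theta$ of (T2) vanishes over $\Delta^*$, hence it vanishes identically, and $\cZ^+$ is locally trivial.
\end{proof}

In particular $Z$ and $Z^+$ have the same analytic singularities, which is a theorem of Koll\'ar \cite{Kol89}.

\section{Smooth lifts}

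We return to projective varieties.

\begin{prop}\label{prop: lift}
Let $Z\to W\leftarrow Z^+$ be a flop of projective $\Qq$-factorial terminal threefolds, and let $X\to Z$ be a feasible resolution. Then $d(Z^+)=d(Z)$, and there is a feasible resolution $X^+\to Z^+$ such that $X\to W\leftarrow X^+$ is a limit of Atiyah flops. The map $X\dasharrow X^+$ is an isomorphism over the open subset of $W$ where $Z\to W$ is one.
\end{prop}

\begin{proof}
At the singular points of $Z^+$ off the flopped curves we use the resolution given by $X$, and the constant family in Definition \ref{def: limit}.

Let $w\in W$ be the image of a flopping curve, and take the deformation of Proposition \ref{prop: move}. Choose trivializations of $\cZ$ and $\cZ^+$ near the singular points of their central fibres. The non-smooth loci of the two families are then disjoint unions of sections $\{P\}\times\Delta$ and $\{P^+\}\times\Delta$. Over $\Delta^*$ the flop identifies neighbourhoods of these loci. This gives a bijection $P\mapsto P^+$ and holomorphic families of isomorphisms
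\[
\phi_t:(Z,P)\longrightarrow(Z^+,P^+),\qquad t\in\Delta^*.
\]
Hence $d(Z^+)=d(Z)$. The maps $\phi_t$ need not extend to $t=0$. But $\Delta^*$ is connected, so by Lemma \ref{lem: rigid} the ideal $I_{P^+}:=\phi_t(I_P)$ does not depend on $t$.

Define $X^+$ near $P^+$ as the blow-up of $I_{P^+}$. Since these ideals are cosupported at points, $X^+$ is a projective variety. Near each singular point $X^+\to Z^+$ is analytically isomorphic to $X\to Z$, so it is a feasible resolution.

Now blow up the constant families of ideals $I_P$ in $\cZ$ and $I_{P^+}$ in $\cZ^+$. We obtain families $\cX$ and $\cX^+$, smooth over $\Delta$, whose central fibres are $X$ and $X^+$ over a neighbourhood of $w$. For $t\ne0$ the ideals correspond under $Z_t\dasharrow Z_t^+$, and their cosupports avoid the flopping curves. So $X_t\dasharrow X_t^+$ is an Atiyah flop.
\end{proof}

We call the map $X\dasharrow X^+$ of Proposition \ref{prop: lift} a \emph{smooth lift} of the flop.

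\begin{lem}\label{lem: induction}
Every desingularized flop over $V$ is a composite of smooth lifts of flops over $V$.
\end{lem}

\begin{proof}
Let $X\to Z\dasharrow Z^+\leftarrow X'$ be the desingularized flop. We use induction on $d=d(Z)$. Let $X\dasharrow X^+$ be a smooth lift. Both $X^+$ and $X'$ are feasible resolutions of $Z^+$, and $d(Z^+)=d$. If $d=0$, they coincide.

In general they are connected by desingularized flops over $Z^+$, by Theorem \ref{thm: Chen}(1). Desingularized flops preserve the Picard number, by the first assertion of Proposition \ref{prop: lift}. So if $X_1\to Z_1\dasharrow Z_1^+\leftarrow X_1'$ is one of them, then $\rho(X_1/Z^+)=d$. The morphism $Z_1\to Z^+$ contracts the flopping curves of $Z_1$, so
\[
d(Z_1)=\rho(X_1/Z_1)=d-\rho(Z_1/Z^+)<d.
\]
The induction hypothesis applies to each of them.
\end{proof}

\begin{lem}\label{lem: toric}
Let $Y$ be smooth, and let $X\to Y$ and $V\to Y$ be projective birational morphisms from normal threefolds. Suppose that $X\to Y$ is toric at $y$ and that, over a neighbourhood of $y$, every prime divisor of $V$ appears on $X$. Then $V\to Y$ is toric at $y$, in the same coordinates.
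\end{lem}

\begin{proof}
Let $p:V\to Y$ be the morphism and $H$ a $p$-very ample divisor. The divisor $A=p^*p_*H-H$ is exceptional, and it is effective by the negativity lemma. Thus $V$ is the blow-up of the ideal $J=p_*\Oo_V(-A)$. The analytic stalk $J_y$ is defined by lower bounds for the orders of vanishing along exceptional divisors. These divisors appear on $X$, so their valuations are monomial. Hence $J_y$ is generated by monomials.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By resolution of singularities, $f$ extends to a birational morphism $\bar f:\bar X\to\bar Y$ of smooth projective threefolds with $\bar f^{-1}(Y)=X$. A factorization of $\bar f$ over $\bar Y$ restricts to one of $f$, after we discard the steps that become isomorphisms. So we may assume that $X$ and $Y$ are projective.

The threefold $Y$ is its own feasible resolution. By Theorem \ref{thm: Chen}(2) and Lemma \ref{lem: induction}, $f$ is a composite of smooth blow-downs and smooth lifts, all over $Y$. Smooth lifts are limits of Atiyah flops by Proposition \ref{prop: lift}.

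Suppose that $X_i\to Y$ is toric at $y$. If $X_i\to X_{i+1}$ is a blow-down, then $X_{i+1}\to Y$ is toric at $y$ by Lemma \ref{lem: toric}. Otherwise we have a smooth lift
\[
X_i\to Z\to W\leftarrow Z^+\leftarrow X_{i+1},
\]
and $Z$, $W$, $Z^+$ are toric at $y$ by the same lemma. Let $w\in W$ be a point over $y$ that is the image of a flopping curve. Then $(W,w)$ is a terminal toric singularity that is not $\Qq$-factorial, hence an ordinary double point \cite[Section 2]{FSTU09}. So $Z$ and $Z^+$ are its two small resolutions near $w$. They are smooth there, and therefore agree with $X_i$ and $X_{i+1}$. Thus $X_i\dasharrow X_{i+1}$ is an Atiyah flop over a neighbourhood of $y$, and $X_{i+1}\to Y$ is toric at $y$ by Lemma \ref{lem: toric}. The last assertion of the theorem follows by induction on $i$.
\end{proof}

Corollary \ref{cor: toroidal} is immediate. If $f$ is toric, the proof of Lemma \ref{lem: toric} shows that every $X_i$ is the blow-up of an invariant ideal, so the whole factorization is toric.

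\begin{proof}[Proof of Corollary \ref{cor: smooth}]
Use the notation of Definition \ref{def: limit} at a singular point $w\in W$. Choose a compact neighbourhood $D\subset U$ of $w$ with smooth boundary, and a collar $A\subset D\setminus\{w\}$ of the boundary. The morphisms $\cX\to\cU\leftarrow\cX'$ are isomorphisms near $A$. By Ehresmann's theorem we can trivialize both families differentiably near the preimages of $D$, in the same way near $A$.

This gives complex structures $J_t$ and $J'_t$ on the preimages of $D$ in $X$ and $X'$. They agree on $A$, converge to the given structures as $t\to0$, and differ by an Atiyah flop for $t\neq0$. Almost complex structures near a given one are parametrized by small sections of $\Lambda^{0,1}\otimes T^{1,0}$. So for small $t$ one cut-off function on $A$ joins both $J_t$ and $J'_t$ to the given structures outside $D$.
\end{proof}

\begin{rem}
In a smooth lift over $Y$ we have $Z\ne W\ne Y$, so $\rho(X_i/Y)\ge d(Z)+2$. If $\rho(X/Y)\le2$, all steps of type (1) are therefore flops of smooth threefolds. Thus the factorization also recovers the case treated by Jiang.
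\end{rem}

\section{Counter-example}

We prove Theorem \ref{thm: counter}. The construction was guided by the hypersurface flips of \cite{Bro99}, but it does not depend on them. We write $ab$ and $abc$ for cones, and also $ab$ for the corresponding invariant curve. If $abc$ and $abd$ are adjacent regular cones and $c+d=\alpha a+\beta b$, then the curve $ab$ has $K$-degree $\alpha+\beta-2$. Its self-intersection on the divisor of $b$ is $-\alpha$.

\vspace{.5em}
\noindent\textbf{Step 1}. Subdivide the octant $e_1e_2e_3$ by inserting, in this order,
\[
v=(1,2,5),\quad q_2=(1,1,2),\quad q_1=(1,1,1),\quad q_4=(1,2,4),\quad q_3=(1,2,3).
\]
We get a projective toric morphism $Y_1\to\Aa^3$. Its maximal cones are $e_1e_3v$, of index two, and the regular cones
\[
\begin{gathered}
e_2e_3v,\quad e_1q_2v,\quad e_1e_2q_1,\quad e_1q_1q_2,\quad e_2q_1q_2,\\
e_2q_2q_3,\quad e_2q_3q_4,\quad q_2q_3q_4,\quad q_2q_4v,\quad e_2q_4v.
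\end{gathered}
\]
Let $D_v,D_1,\dots,D_4$ be the divisors of $v,q_1,\dots,q_4$. Strict transforms keep their names.

\vspace{.5em}
\noindent\textbf{Step 2}. The chart $e_2e_3v$ has coordinates $x$, $y_1=y/x^2$, $z_1=z/x^5$. It contains the strict transforms
\[
\Gamma=\{z_1=y_1^2-x^3=0\},\qquad L=\{z_1=y_1=0\}
\]
of the $T$-invariant curves $\{z=y^2-x^7=0\}$ and $\{z=y=0\}$. Blow up $\Gamma$, and then $L$. Call the result $Y_2$, and the exceptional divisors $F$ and $H$ respectively.

One chart of the first blow-up is $\{uz_1=y_1^2-x^3\}$, whose only singular point is the origin $P$. The other chart has coordinates $x,y_1,1/u$, and $1/u=\zeta/x$ with $\zeta=z/(y^2-x^7)$. We describe it torically in the coordinates $(x,y,\zeta)$, where we put
\[
v'=(1,2,1),\qquad h=(0,1,1).
\]
It is the chart $e_2e_3v'$, and the second blow-up replaces it by $e_2hv'$ and $e_3hv'$. On the chart $e_1e_3v$ the function $x^7/y^2$ is regular and vanishes on $D_v$, so near $D_v$ the function $\zeta$ is a unit times $z/y^2$. Near $D_v$, that chart is therefore the chart $e_1e_3v'$ in the new coordinates.

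\vspace{.5em}
\noindent\textbf{Step 3}. Let $S$ be the strict transform of $\{z=0\}$. The centres in Step 2 are Cartier divisors on $S$, so $S$ is the same surface in $Y_1$ and $Y_2$. Its only compact curve is $\gamma=e_3v'$. A neighbourhood of $\gamma$ in $Y_2$ is described by the cones $e_1e_3v'$ and $e_3hv'$, with the relation
\[
e_1+2h=e_3+v'.
\]
Hence $K_{Y_2}\cdot\gamma<0$ and $S\cdot\gamma<0$. All other compact curves meet $S$ non-negatively. So $\gamma$ spans an extremal ray of $\overline{NE}(Y_2/\Aa^3)$ that contains no other curve. Its flip $Y_3$ is projective over $\Aa^3$, and replaces the two cones by the regular cones $e_1hv'$ and $e_1e_3h$.

\vspace{.5em}
\noindent\textbf{Step 4}. The only singular point of $Y_3$ is $P$. Let $X$ be its blow-up. Then $X$ is smooth, and the exceptional divisor $E$ is a quadric cone of discrepancy $1$. The morphism $X\to\Aa^3$ is projective and $T$-equivariant. It has the eight exceptional divisors $D_v,D_1,\dots,D_4,E,F,H$.

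\begin{proof}[Proof of Theorem \ref{thm: counter}]
\emph{There is no flop.} A flopping curve is compact, is $K$-trivial and does not move. In particular it is $T$-invariant. The compact curves that do not lie over the origin are fibres of $F$ and $H$, of $K$-degree $-1$. The fibre over the origin is the union of $D_v,D_1,\dots,D_4,E$ and the flipped curve $e_1h$.

The divisors $D_1$ and $D_3$ are planes with normal bundle $\Oo(-2)$. All curves on them, and all curves on $E$, are $K$-negative. None of $v,q_2,q_4$ lies in the span of $(2,7,0)$ and $(0,0,1)$, so $T$ acts transitively on the open toric orbit of each of $D_v,D_2,D_4$. The remaining invariant curves are therefore those in the table below, together with $e_1v$, $e_2v$ and the fibre $\ell$ of the first blow-up over the cusp of $\Gamma$.
\[
\begin{array}{c|c|c}
\text{curve}&\text{relation}&K_X\text{-degree}\\\hline
e_1q_2&q_1+v=3q_2-e_1&0\\
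q_2v&e_1+q_4=2q_2&0\\
q_2q_4,\ e_2q_4&q_3+v=2q_4&0\\
e_2q_2&q_1+q_3=2q_2+e_2&1\\
q_4v&e_2+q_2=3q_4-2v&-1\\
e_1h&e_3+v'=e_1+2h&1\\
hv'&e_1+e_2=v'-h&-2
\end{array}
\]
The four $K$-trivial curves have non-negative self-intersection on $D_2$ or $D_4$, so they move. The three curves outside the table are not $K$-trivial:
\begin{itemize}
\item The curve $e_1v$ is $K$-negative on $Y_1$, since $2q_2+e_3=e_1+v$. It avoids $\Gamma$, $L$ and $P$, and the flip does not increase its $K$-degree \cite[Lemma 3.38]{KM98}.
\item The curve $e_2v$ has $K$-degree $-1$ on $Y_1$, since $e_3+q_4=v$. It is the closure of the $z_1$-axis and meets $\Gamma$ in a reduced point. After the blow-up of $\Gamma$ it avoids $L$ and $\gamma$ and passes through $P$. Its $K_X$-degree is $-1+1+1=1$.
\item The curve $\ell$ has $K$-degree $-1$ after the blow-up of $\Gamma$. It meets $L$ transversally at one point, avoids $\gamma$ on $Y_2$, and passes through $P$. Its $K_X$-degree is also $1$.
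\end{itemize}

\emph{There is no smooth blow-down.} The contracted divisor would be covered by compact curves, so it would be one of the eight exceptional divisors. It would be either a plane with normal bundle $\Oo(-1)$, or a $\Pp^1$-bundle over a smooth curve with fibres of $K$-degree $-1$. We exclude each divisor.
\begin{itemize}
\item $E$ is singular at its vertex, and $F$ is singular along $\ell$.
\item $H$ is not compact, and its compact curves $e_1h$ and $hv'$ meet.
\item $D_1$ and $D_3$ are planes with normal bundle $\Oo(-2)$.
\item $D_4\cong\mathbb F_2$, and its only ruling is $K$-trivial.
\item $D_2$ and $D_v$ are toric surfaces with six and seven invariant curves, so their Picard numbers exceed two.\qedhere
\end{itemize}
\end{proof}

The curves $e_2v$ and $\ell$ are $K$-trivial on $Y_3$ and pass through its singular point. This is the situation handled by Proposition \ref{prop: move}.

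\begin{rem}
The proof applies to the preimage of any small ball around the origin. So limits are also needed in Theorem \ref{thm: main} when $X$ and $Y$ are projective: for any smooth projective extension $\bar X\to\Pp^3$ of the example, no flop or smooth blow-down over $\Pp^3$ changes the preimage of that ball.
\end{rem}

\end{document}
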